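\documentclass[11pt]{amsart}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathcal{F}}

\begin{document}

\title{The classification of $(1,1)$-knots and their tunnels}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine all $(1,1)$-positions and all tunnels of every $(1,1)$-knot in
$S^3$. A hyperbolic $(1,1)$-knot that is not $2$-bridge has a unique
$(1,1)$-position, unless it arises by twisting a $2$-bridge link, in which case
it has at most two. Every regular tunnel of a $(1,1)$-knot is built from a
tunnel of a torus knot. A $(1,1)$-knot has at most five inequivalent tunnels,
and the list of tunnel phenomena proposed by Cho and McCullough is complete for
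these knots.
\end{abstract}

\maketitle

\section*{Introduction}

S. Cho and D. McCullough~\cite{CMtree} classified the tunnels of tunnel
number~$1$ knots by their cabling sequences, and in~\cite{CMtorus} they computed
these sequences for torus knots. To classify the knots themselves, one must know
which tunnels belong to the same knot. This is known for torus
knots~\cite{BRZ,Moriah}, satellite knots~\cite{MS} and $2$-bridge
knots~\cite{Kobayashi}. All of these are $(1,1)$-knots, that is, they have a
$1$-bridge position with respect to a Heegaard torus. Here we solve the problem
for all $(1,1)$-knots.

In~\cite{CMiter}, Cho and McCullough listed seven possibilities for the set of
tunnels of a knot, three of them suggested by computations of J. Berge, and
raised the possibility that the list is complete. Five of the seven concern
$(1,1)$-knots. We prove that these five occur and that there are no others. The
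remaining two concern knots with no $(1,1)$-position, which we do not treat.

The closest earlier results are those of C. Hayashi and H. Goda.
Hayashi~\cite{Hayashi} showed that if a knot which is neither $2$-bridge nor a
satellite has two $(1,1)$-positions, then either it comes from twisting a
$2$-bridge link, or the two tori can be made to share a twice-holed torus. Goda
and Hayashi~\cite{GH} compared a $(1,1)$-position with an arbitrary tunnel and
obtained four alternatives. These results do not list or count the positions or
the tunnels. Regular tunnels of $(1,1)$-knots other than torus knots were
constructed in~\cite{GH,CMsplit,CMiter}.

Section~\ref{sec:results} states the main results, and
Sections~\ref{sec:review} and~\ref{sec:flat} set up the tools. In
Section~\ref{sec:pants} we show that a $(1,1)$-position shares two pairs of
pants with any other position or tunnel. The idea of aligning two splittings,
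and the move by which they then differ, come from the work of H. Rubinstein and
M. Scharlemann on closed manifolds~\cite{RS2} (see also~\cite{BS}), but we do
not use their classification. We find all positions and tunnels in
Section~\ref{sec:all}, identify the regular tunnels in
Section~\ref{sec:regular}, and count them in Section~\ref{sec:count}.
Section~\ref{sec:applications} gives examples and an application to chirality.

\section{The main results}
\label{sec:results}

Let $K$ be a knot in $S^3$ with exterior $E$. A \textit{$(1,1)$-position} of $K$
is a torus $T$ bounding solid tori $V$ and $W$ that meet $K$ in
boundary-parallel arcs $\kappa_V$ and $\kappa_W$. Write $T\cap K=\{z,w\}$ and
$P=T\cap E$. The manifolds $V_E=V\cap E$ and $W_E=W\cap E$ are genus-$2$
handlebodies. Tubing $P$ along $\kappa_V$ or $\kappa_W$ gives the Heegaard
surfaces of the \textit{upper} and \textit{lower} tunnels of $T$. A tunnel of a
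nontrivial knot is \textit{regular} if it is not an upper or lower tunnel of any
position. Positions, or tunnels, are \textit{equivalent} if they differ by an
orientation-preserving homeomorphism of $(S^3,K)$.

An \textit{arc} in $T$ joins $z$ to $w$. It is a \textit{shadow} of $\kappa_V$
if $\kappa_V$ is parallel to it in $V$, and similarly for $\kappa_W$. Arcs, and
curves in $P$, are considered up to isotopy fixing $z$ and~$w$.

\begin{definition}
Let $a$ be a nonseparating curve in $P$ that winds $p$ times around $V$ and $q$
times around $W$. It is a \textit{$V$-curve} if $p\geq 2$, it misses a shadow of
$\kappa_V$, and it is primitive in $W_E$. It is \textit{longitudinal} if also
$q=1$. The \textit{$W$-curves} are defined by exchanging $V$ and~$W$.
\end{definition}

For a $V$-curve $a$, let $V_a$ be a collar in $V$ of the annulus $T-N(a)$, chosen
to contain $\kappa_V$ as a boundary-parallel arc. The rest of $V$ is a solid
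torus $U$, and $W_E\cup U$ is a handlebody because $a$ is primitive. So the
boundary of $V_a\cup N(\kappa_W)$ is the Heegaard surface of a tunnel $\tau_a$
of $K$. If $a$ is longitudinal, it also misses a shadow of $\kappa_W$
(Section~\ref{sec:flat}), and $T_a=\partial V_a$ is a $(1,1)$-position. In that
case $K$ is obtained from one component of a $2$-bridge link by $p$ full twists
along the other. The same constructions apply to $W$-curves.

\begin{theorem}\label{thm:all}
Let $T$ be a $(1,1)$-position of a hyperbolic knot $K$ that is not $2$-bridge.
Up to isotopy:
\begin{enumerate}
\item[(i)] Every $(1,1)$-position of $K$ is $T$, or is $T_a$ for a longitudinal
$V$- or $W$-curve~$a$.
\item[(ii)] Every tunnel of $K$ is an upper or lower tunnel of one of these
positions, or is $\tau_a$ for a $V$- or $W$-curve $a$ that is not longitudinal.
\end{enumerate}
\end{theorem}

For a longitudinal curve $a$, we will see that there is a unique shortest
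sequence of arcs $\sigma_0,\ldots,\sigma_n$ in $T-a$, from a shadow of
$\kappa_V$ to a shadow of $\kappa_W$, in which consecutive arcs have disjoint
interiors. The arc $\sigma_{i+1}$ is obtained from $\sigma_{i-1}$ by some number
$j_i\neq0$ of half-twists about $\sigma_i$. Call $(j_1,\ldots,j_{n-1})$ the
\textit{twist sequence} of~$a$.

\begin{theorem}\label{thm:positions}
In Theorem~\ref{thm:all}, $T$ contains at most one longitudinal curve. If there
is none, then $T$ is the only $(1,1)$-position of $K$ up to isotopy. If there is
one, $a$, then $T$ and $T_a$ are the only positions, and they are equivalent
exactly when the twist sequence of $a$ is a palindrome.
\end{theorem}

\noindent A $(1,1)$-position is determined by the slope sequence of its upper
tunnel~\cite{CMsemi}. So this theorem, with the known results for torus,
satellite and $2$-bridge knots, classifies the $(1,1)$-knots.

The regular tunnels all begin with the sequences computed in~\cite{CMtorus}.

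\begin{theorem}\label{thm:regular}
In Theorem~\ref{thm:all}, suppose that $\tau_a$ is regular. Then its cabling
sequence is that of a tunnel $\delta$ of the nontrivial torus knot $a$, followed
by cablings that all retain~$\delta$.
\end{theorem}

\noindent Proposition~\ref{prop:regular} tells exactly when $\tau_a$ is regular.
The last theorem applies to all $(1,1)$-knots.

\begin{theorem}\label{thm:count}
Suppose that a nontrivial $(1,1)$-knot has $n$ positions and $r$ regular
tunnels, up to equivalence. Then $(n,r)$ is one of
\[(1,0),\quad (2,0),\quad (1,1),\quad (2,1),\quad (1,2),\]
and each of these occurs. In particular a $(1,1)$-knot has at most five
inequivalent tunnels, and this bound is attained. For hyperbolic knots that are
not $2$-bridge, the same list holds up to isotopy.
\end{theorem}

\begin{corollary}\label{cor:chiral}
Every nontrivial amphichiral $(1,1)$-knot is $2$-bridge.
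\end{corollary}

\section{Tunnels, disks and annuli}
\label{sec:review}

We first recall what we need from~\cite{CMtree}. A tunnel corresponds to a
nonseparating disk $\tau$ in an unknotted genus-$2$ handlebody $H$, and its knot
$K_\tau$ is the core of $H$ cut along $\tau$. The disk is \textit{primitive} if
$K_\tau$ is trivial. The complex of nonseparating disks consists of triangles
joined along edges in the pattern of a tree. Thus a closed edge separates the
third vertices of the triangles that contain it. The primitive disks span a
connected subcomplex. The chain of triangles leading from this subcomplex to a
nonprimitive $\tau$ gives the \textit{cabling sequence} of $\tau$, and the other
two disks of the last triangle are its \textit{principal pair}. The tunnel
$\tau$ is regular if and only if it is disjoint from no primitive disk, or
equivalently, its principal pair contains none.

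We will use two theorems of C. Gordon~\cite{Gordon}. First, a $2$-string tangle
in a ball is trivial if its exterior is a handlebody and each string is
unknotted. Second, suppose that three disjoint curves lie on a genus-$2$
handlebody, and that adding $2$-handles along any one or any two of them gives a
handlebody. Then the handlebody is $\Pi\times I$ for a pair of pants $\Pi$, and
the curves are $\partial\Pi\times\{1/2\}$.

We also use a standard fact. Attach a solid torus to a handlebody $R$ along an
incompressible annulus that winds at least twice around the solid torus. The
result is a handlebody exactly when the annulus is primitive in $R$. By Dehn
filling, the annulus is also primitive if attaching a copy of
$S^1\times S^1\times I$ along it gives a compression body.

Let $\alpha\subset P$ bound the meridian disk of $V$ that misses $\kappa_V$, and
define $\beta$ likewise for $W$. The shadows of $\kappa_V$ are the arcs that miss
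$\alpha$. The curves that compress $P$ in $V_E$ are $\alpha$ and the boundaries
of neighborhoods of these shadows (see~\cite{Saito}). The next lemma collects
known facts~\cite{Hayashi,Saito}.

\begin{lemma}\label{lem:small}
\begin{enumerate}
\item[(a)] If compressing curves for $V_E$ and $W_E$ meet at most once, then $K$
is trivial.
\item[(b)] If a nonseparating curve misses both $\alpha$ and a shadow of
$\kappa_W$, then $K$ is trivial or $2$-bridge.
\item[(c)] If shadows of $\kappa_V$ and $\kappa_W$ have disjoint interiors, then
$K$ is a torus knot, possibly trivial.
\item[(d)] If a curve with $p,q\geq2$ misses shadows of both $\kappa_V$ and
$\kappa_W$, then $K$ is not hyperbolic.
\end{enumerate}
\end{lemma}

\begin{proof}
In (a) there is a common shadow, and in (c) the knot can be moved into $T$. In
(b), either the curve is $\alpha$ and there is a common shadow, or it bounds a
disk in $V$ meeting $K$ once. Compressing $T$ along that disk gives a sphere
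bounding two tangles with handlebody exteriors. One is split by the disk bounded
by $\alpha$, and the other has unknotted strings, so both are trivial.

In (d), $K$ lies in a bicollar of the annulus complementary to the curve, with
one maximum. This bicollar is a knotted solid torus. If $K$ lies in a ball in it,
then re-embedding the annulus in a plane shows that $K$ is trivial. Otherwise $K$
is a torus knot or a satellite.
\end{proof}

\begin{lemma}\label{lem:annuli}
Let $S$ be a compressible subsurface of the boundary of an irreducible
$3$-manifold. Take disjoint incompressible proper annuli that miss $\partial S$,
none of them parallel into $S$. Then some compressing disk for $S$ misses them
all.
\end{lemma}

\begin{proof}
Choose a compressing disk that meets the annuli minimally. By the usual
surgeries, all intersections are spanning arcs of the annuli. An outermost arc in
the disk would give a boundary compression of one annulus. The resulting disk
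misses all the annuli, and it is a compressing disk because that annulus is not
parallel into~$S$.
\end{proof}

\begin{lemma}\label{lem:cable}
Suppose that an incompressible annulus cuts off a solid torus $U$ from $V_E$,
and that $U\cap\partial V_E$ is an annulus in $P$ whose core $a$ winds $p\geq2$
times around $U$. Then $a$ is nonseparating, misses a shadow of $\kappa_V$, and
winds $p$ times around $V$. Moreover $\overline{V-U}=V_a$.
\end{lemma}

\begin{proof}
Cut $V_E$ along a compressing disk for $P$ that misses $U$. One piece is the
exterior of an unknotted arc in a ball, and no curve of $P$ is a proper power
there. So the disk is separating, and $U$ lies in the other piece, which is a
copy of $V$. In that piece the frontier of $U$ must be parallel to the annulus
complementary to~$a$.
\end{proof}

\section{Cone points and trees}
\label{sec:flat}

This section turns arcs and curves in $T$ into objects of plane geometry. It is
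a flat version of the trees of~\cite{KLS}.

Identify $T$ with $\R^2/\Z^2$ so that $z$ is the origin, the meridians of $V$
are vertical, and those of $W$ are horizontal. A curve of slope $\pm(p,q)$ then
winds $|p|$ times around $V$ and $|q|$ times around $W$. Let $\F$ be the metric
completion of the universal cover of $T-\{z\}$, based at $w$. It is a CAT(0)
space, flat except at the added \textit{cone points}. The directions at a cone
point form a line. A simple closed polygon in $\F$ bounds a flat disk with no
cone point in its interior.

An \textit{edge} is a straight segment that joins two cone points and contains no
other. Its ends are \textit{adjacent}. The edges of a given slope form a forest,
whose components we call \textit{trees}. Trees are convex, so two of different
slopes meet in at most one point. The components of the complement of the forest
are the \textit{strips} of that slope. Each strip separates $\F$, and its closure
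is a convex Euclidean strip. Cone points on opposite sides of a strip are
adjacent. A tree that meets the closure of a strip of another slope crosses that
strip.

A point of $\F$ other than a cone point is a homotopy class of paths from $w$.
Dragging $w$ along such a path gives a flat structure on $(T,z,w)$. To a cone
point $u$ we assign the short straight arc $\sigma_u$, in the structure given by
a point near $u$. In the structure given by a point of a tree, $z$ and $w$ lie on
one closed geodesic, and we assign to the tree a parallel geodesic. Neither
assignment depends on the point chosen.

By the Birman exact sequence, $\pi_1(T-\{z\})$ acts transitively on the arcs and
on the nonseparating curves of each slope. The stabilizer of an arc is generated
by a loop around $z$, and that of a curve $a$ is $\pi_1(T-\{z\}-a)$; see
\cite{KLS}. These are also the stabilizers of the corresponding cone point and
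tree. So cone points correspond bijectively to arcs, and trees to nonseparating
curves. Moreover:
\begin{enumerate}
\item[(F1)] $u$ lies in a tree if and only if $\sigma_u$ misses its curve.
\item[(F2)] Distinct $u$ and $v$ are adjacent if and only if $\sigma_u$ and
$\sigma_v$ have disjoint interiors. Then $\sigma_u\cup\sigma_v$ has the slope of
the edge~$uv$.
\item[(F3)] Trees of different slopes meet if and only if their curves can be
placed so that all crossings have the same sign.
\end{enumerate}
In each case the first condition supplies a flat structure in which the arcs and
curves are straight. Conversely, the configuration can be straightened. For (F3),
put $z$ and $w$ at the centers of their complementary parallelograms, or use (F1)
if they lie in the same one.

Let $A$ and $B$ be the trees of $\alpha$ and $\beta$. Their cone points are the
shadows of $\kappa_V$ and $\kappa_W$. Let $d_V$ be the number of vertical strips
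that separate $A$ from $B$, and $d_W$ the number of horizontal ones.

\begin{lemma}\label{lem:far}
If $K$ is hyperbolic and not $2$-bridge, then $d_V,d_W\geq2$, and no cone point
of $A$ is adjacent to a cone point of~$B$.
\end{lemma}

\begin{proof}
If $d_V\leq1$, then $B$ meets a vertical tree whose curve misses $\alpha$.
Vertical and horizontal trees meet only at cone points, so
Lemma~\ref{lem:small}(b) applies. The last statement is
Lemma~\ref{lem:small}(c).
\end{proof}

The following criterion is a form of results of J. Dean~\cite{Dean} and
Berge~\cite{Berge}.

\begin{lemma}\label{lem:primitive}
Let $a$ be a nonseparating curve with slope $(p,q)$ and tree $C$. If $q=0$ and
$a$ is primitive in $W_E$, then $a$ misses $\beta$. If $q>0$, then $a$ is
primitive in $W_E$ if and only if $C$ meets $B$ in a point $y$ and at least one
of the following holds:
\begin{enumerate}
\item[(M)] $y$ is joined in $B$ to a cone point $b$ by a segment that crosses
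just one strip of slope $(p,q)$.
\item[(S)] $y$ is joined in $C$ to a cone point $v$ by a segment that crosses
just one horizontal strip.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that $a$, in minimal position, crosses $\beta$ in both directions. In $T$
cut along $\beta$, it has returning arcs on both boundary circles. Those on one
circle enclose $z$, and the others enclose $w$. Choose a shadow of $\kappa_W$
that crosses each returning arc once and each other arc at most once. The disks
given by this shadow and by $\beta$ cut $W_E$ into a ball. The word read by $a$
is cyclically reduced, and contains the letter dual to $\beta$ with both signs.
Such a word is not primitive~\cite{CMZ}.

By (F3) we may now assume that $q>0$ and $C\cap B=\{y\}$. If $y$ is a cone point,
then $a$ is the $q$th power of a generator. In that case primitivity, (M) and (S)
are each equivalent to $q=1$.

Otherwise, use the flat structure at $y$. Here $w=(r/q)(p,q)$ with $0<r<q$, so
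$w=(k/q,0)$ in $T$, where $0<k<q$ and $k\equiv rp\pmod q$. The two horizontal
arcs from $z$ to $w$ are shadows of $\kappa_W$, and their disks cut $W_E$ into a
ball. The curve $a$ reads a positive cyclic word of length $q$. The places of one
letter form a progression of length $k$ and difference $p^{-1}$ in $\Z/q$.
By~\cite{OZ}, the word is primitive exactly when $k$ is prime to $q$ and these
places form a progression of difference $k^{-1}$.

This always holds when $k\equiv\pm1$, which is condition (M). If $2\leq k\leq
q-2$, an interval of length $k$ in $\Z/q$ shares $k-1$ points with its translate
by $d$ only for $d=\pm1$. So the progression determines its difference up to
sign, and $a$ is primitive exactly when $k\equiv\pm p$. This says that
$r\equiv\pm1$, which is condition~(S).
\end{proof}

When $K$ is neither trivial nor $2$-bridge, Lemma~\ref{lem:small}(b) now shows
that a $V$-curve has $q\neq0$. Its tree $C$ meets $A$ in a cone point $x$ and
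meets $B$ in a point $y$. We write $u$ for the cone point of $C$ adjacent to $x$
in the direction of $y$, and keep this notation from now on. If the curve is
longitudinal, then $y$ is a cone point, and the path from $x$ to $y$ in $C$ gives
the arcs $\sigma_0,\ldots,\sigma_n$ of Section~\ref{sec:results}. Its signed
angles are the numbers~$j_i\pi$.

\section{The common pairs of pants}
\label{sec:pants}

In this section and the next, $K$ is hyperbolic and not $2$-bridge. Let $Q$ be
either the Heegaard surface of a tunnel, or the part in $E$ of a second
$(1,1)$-position. Then $\chi(Q)=-2$, and $Q$ divides $E$ into pieces $X$ and $Y$,
each a handlebody or a compression body. Isotopies may slide $\partial Q$ through
meridians.

Call $P$ and $Q$ \textit{balanced} if they are transverse with disjoint
boundaries, no curve of $P\cap Q$ bounds a disk in $V_E$ or $W_E$, and
\[\chi(P\cap X)=\chi(P\cap Y)=\chi(Q\cap V)=\chi(Q\cap W)=-1\ .\]
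The next proof uses the method of~\cite{RS1}, with a count of saddles as
in~\cite{Johnson}.

\begin{proposition}\label{prop:balanced}
$P$ and $Q$ can be made balanced by isotopy.
\end{proposition}

\begin{proof}
Let $g\colon E\to[0,1]$ be a sweepout whose levels $Q_r$, $0<r<1$, are copies of
$Q$. Each of the two extreme levels is the union of a graph and a (possibly
empty) subsurface of $\partial E$, and we keep $\partial P$ in these subsurfaces.
Since $\alpha$ and $\beta$ bound disks, there is an isotopy $P_t$, $0\leq
t\leq1$, of $P$ such that $\alpha$ is a regular level curve of $g|P_0$ and
$\beta$ is one of $g|P_1$. Make it generic, as in~\cite{RS1}. Then, away from the
extreme levels, $g|P_t$ is Morse with distinct critical values, except at
finitely many $t$. At those there is one birth or death, or two critical points
share a level.

For a regular value $r$, color $P_t$ by the two sides of $Q_r$. Recolor each
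maximal disk of $P_t$ bounded by a curve of intersection to match its
surroundings. Let $-m(t,r)$ be the Euler characteristic of the part colored by
the lower side. As $r$ increases, $m$ goes from $0$ to $2$. It changes only at a
saddle whose three adjoining level curves are nontrivial in $P_t$, and then it
increases by~$1$.

We claim that some level with $m=1$ contains no compressing curve of $P_t$.
Suppose not. Label $t$ by $V$ or $W$ if some regular level curve of $g|P_t$ is a
compressing curve for $V_E$ or $W_E$, respectively. These are open conditions,
and they exclude each other by Lemma~\ref{lem:small}(a). Every $t$ that has a
level with $m=1$ is labeled. So there is an exceptional $t_0$, with label $V$
just before it and $W$ just after it, at which $m$ jumps from $0$ to $2$ across a
level containing two saddles. On the two sides of $t_0$, the level between these
saddles contains compressing curves $c_V$ and $c_W$. Each is a boundary component
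of the surface obtained from the sublevel set by attaching one of two disjoint
bands. Hence they meet in at most four points, and by Lemma~\ref{lem:small}(a) in
at least two.

Let $Z$ be a neighborhood in $P_{t_0}$ of the singular components of the double
level. It contains $c_V$ and $c_W$, so it is connected. It has $\chi(Z)=-2$ and
nontrivial boundary curves, so its complement consists of annuli. If $Z$ has
genus $1$, the bands are attached to a single circle with linked feet. Then $c_V$
and $c_W$ meet once, which is impossible. Otherwise $Z$ is a four-holed sphere,
and some nonseparating curve misses both $c_V$ and $c_W$. They cannot then be
$\alpha$ and $\beta$. If just one of them separates, Lemma~\ref{lem:small}(b)
applies. If both separate, they surround shadows with disjoint interiors, since
they meet in at most four points, and Lemma~\ref{lem:small}(c) applies. This
proves the claim.

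Take $P$ and $Q$ as in the claim. Remove the curves that are trivial in $P$ by
surgering $Q$ along innermost disks of $P$. No remaining curve bounds a disk in
the new surface, since an innermost one would compress $P$. So the sphere
components miss $P$, and we discard them. Call the result $Q'$, with sides $X'$
and $Y'$. We have $\chi(P\cap X')=-1$. The closed orientable surface
$\partial(X'\cap V)$ has even Euler characteristic, so $\chi(Q'\cap V)$ is odd,
and hence at most $-1$. The same holds for $Q'\cap W$. Had any surgery been a
compression, $Q'$ would consist of tori and annuli. So $Q'$ is isotopic to $Q$,
and it is balanced with~$P$.
\end{proof}

\begin{proposition}\label{prop:pants}
After an isotopy of $Q$, there is a Seifert fibered submanifold $N$ of $E$,
containing $\partial E$ and fibering it by meridians, such that:
\begin{enumerate}
\item[(i)] $P\cap N$ and $Q\cap N$ consist of vertical annuli, and no fiber in
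$P$ bounds a disk in $V_E$ or $W_E$.
\item[(ii)] Outside $N$, the surfaces $P$ and $Q$ coincide in two pairs of pants,
which cut $\overline{E-N}$ into genus-$2$ handlebodies $R_V\subset V$ and
$R_W\subset W$.
\end{enumerate}
\end{proposition}

\begin{proof}
Choose a balanced position with the fewest curves of intersection. Each of
$P\cap X$, $P\cap Y$, $Q\cap V$, $Q\cap W$ consists of annuli and one component
of Euler characteristic $-1$. Call these components $F_X$, $F_Y$, $G_V$, $G_W$.

If an annulus, a pair of pants or a once-holed torus is compressible, then one of
its boundary curves bounds a disk on the side of the compression. Therefore
$P\cap X$ and $P\cap Y$ are incompressible in $X$ and $Y$. So no curve of $P\cap
Q$ bounds a disk in $X$ or $Y$, and $Q\cap V$ and $Q\cap W$ are incompressible in
$V_E$ and $W_E$. No annulus among these pieces is parallel into the other
surface. For the region of parallelism could contain only annuli, and an
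innermost one would let us remove two curves of intersection.

The components of $X\cap V$ are cut from $V_E$ by incompressible surfaces, so
they are handlebodies, and none is a ball. Since $\chi(\partial(X\cap V))=-2$,
one of them, $R_{XV}$, has genus $2$, and the others are solid tori. The boundary
of $R_{XV}$ contains $F_X$ and $G_V$. Define $R_{XW}$, $R_{YW}$ and $R_{YV}$ in
the same way. These four regions are arranged in a cycle, with one of $F_X$,
$G_W$, $F_Y$, $G_V$ between each two consecutive ones.

By Lemma~\ref{lem:annuli}, some compressing disk for $Q$ in $X$ misses the annuli
of $P\cap X$. Choose one that meets $F_X$ minimally. It does meet $F_X$, because
the pieces of $Q$ are incompressible. An outermost subdisk $D$ lies in $R_{XV}$
or $R_{XW}$, say the former. Its boundary consists of an essential arc of $F_X$
and an arc $\eta$ in a piece of $Q$. Since $F_X$ is incompressible, $\eta$ is
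essential in that piece. The piece is not an annulus, since boundary compressing
it along $D$ would give a compressing disk for $F_X$. So $\eta\subset G_V$.

Take a regular neighborhood in $R_{XV}$ of $D$ together with the one or two
curves of $P\cap Q$ that it meets. Shrinking it slightly gives a product
$\Pi\times I$, where $\Pi$ is a pair of pants, whose ends are essential
subsurfaces of the interiors of $F_X$ and $G_V$. The rest of $R_{XV}$ consists of
solid tori.

The same argument applies to $F_Y$, $G_V$ and $G_W$. Thus, of any two consecutive
regions in the cycle, one contains such a product. It follows that two opposite
regions do. Renaming $X$ and $Y$ if necessary, we have products $J_1\subset
R_{XV}$ and $J_2\subset R_{YW}$.

The boundaries of $R_{XW}$ and $R_{YV}$ consist of the ends of $J_1$ and $J_2$,
together with annuli. Remove thin collars of those annuli from these two regions.
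Let $N$ be the closed complement in $E$ of the two shrunken regions and of
$J_1\cup J_2$. Then $P\cup Q$ cuts $N$ into solid tori, whose boundaries are
unions of annuli that are incompressible in them. So $N$ is Seifert fibered with
all these annuli vertical. Finally, push $Q$ across $J_1$ and $J_2$ onto $P$. The
fibers in $P$ are nontrivial in $V_E$ and $W_E$, because the pieces of $P$ are
$\pi_1$-injective in the adjoining regions, and the regions are
$\pi_1$-injective in $V_E$ or $W_E$.
\end{proof}

\section{The positions and the tunnels}
\label{sec:all}

We now prove Theorem~\ref{thm:all}, starting from Proposition~\ref{prop:pants}.

Since $E-N$ is connected and tori separate $S^3$, each component of $N$ has
connected frontier. Its base is planar, since it lies in $S^3$. The component
$N_0$ that contains $\partial E$ has no exceptional fiber, for together with a
meridian disk of $K$ this would produce a punctured lens space. So $N_0$ is a
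collar of $\partial E$. Any other component is a solid torus or the exterior of a
nontrivial torus knot.

The pants decomposition of $P$ has two curves. Either both are nonseparating, or
one of them is a separating curve $s$. In the first case they cobound a
once-punctured annulus. Their linking numbers with $K$ then have opposite parity,
so they lie in different components of $N$. In the second case $s$ is unknotted
and has linking number $0$ with $K$. In neither case do both curves lie in~$N_0$.

Suppose that a component of $N$ is a torus knot exterior. Its regular fibers are
knotted, so it contains just one of the two curves. Thus $P$ cuts it into two
pieces. These are $\pi_1$-injective in handlebodies, so each is a solid torus
with one exceptional fiber. This contradicts Lemmas~\ref{lem:cable}
and~\ref{lem:small}(d). So all components other than $N_0$ are solid tori, and
there are three cases.
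\smallskip

\noindent\textsl{Case I.} Both curves lie in one solid torus.
\smallskip

One of them is $s$, and a vertical annulus in $V_E$ or $W_E$ joins it to the
other. By Lemma~\ref{lem:annuli}, some compressing curve of $P$ misses $s$. But a
separating curve that misses a compressing curve is itself a compressing curve.
This contradicts Proposition~\ref{prop:pants}(i).
\smallskip

\noindent\textsl{Case II.} One curve lies in $N_0$ and the other in a solid
torus $N_1$.
\smallskip

Each pair of pants has one boundary curve on $N_1$ and two on $N_0$. Capping off
the latter with meridian disks of $K$ gives a disk, so $N_1$ has no exceptional
fiber. We may therefore assume that $P$ and $Q$ agree in $N_1$. Their common
part, capped off, is a sphere that cuts $K$ into arcs $k_1,k_2,k_3,k_4$, in cyclic
order. It bounds the tangles $k_1\cup k_3$ and $k_2\cup k_4$, whose exteriors are
copies of the handlebodies $R_V$ and $R_W$.

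The frontier of $N_0$ is divided into annuli $\Gamma_i$ around the $k_i$. Say
that $Q$ \textit{tubes} $k_i$ if some annulus of $Q\cap N_0$ has the same
boundary as $\Gamma_i$. A closed $Q$ tubes two opposite arcs. A $(1,1)$-position
tubes just one arc, and that arc is unknotted in its ball, since its complement
there is one of the solid tori of the position. If $Q$ tubes $k_i$, then
$\Gamma_{i-1}$ and $\Gamma_{i+1}$ are nonseparating annuli in one side of $Q$.
Lemma~\ref{lem:annuli} then gives a disk splitting the tangle $k_{i-1}\cup
k_{i+1}$, so that tangle is trivial.

All this applies to $P$ as well. Say that $P$ tubes $k_1$. Then $k_2\cup k_4$ is
trivial and $k_1$ is unknotted. Since $K$ is not $2$-bridge, $k_1\cup k_3$ is
nontrivial, so $k_3$ is knotted by Gordon's theorem. Thus $Q$ tubes neither $k_2$
nor $k_4$. If $Q$ is a $(1,1)$-position, it must tube $k_1$, and it is isotopic
to~$P$.

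If $Q$ is closed, it cuts $N_0$ into three pieces, one of which contains
$\partial E$. If that were the piece at $\Gamma_1$, then the meridian of $k_1$
would be primitive in the exterior of $k_1\cup k_3$, and $k_3$ would be
unknotted. The other two choices give the upper and lower tunnels of~$T$.
\smallskip

\noindent\textsl{Case III.} The curves lie in different solid tori $N_1$ and
$N_2$.
\smallskip

In $N_0$, the surface $Q$ is isotopic either to $P$ or to one of the two tubings
of $P$. In each of $N_1$ and $N_2$, both surfaces are single annuli with the same
boundary. There is one such annulus up to isotopy if $N_j$ has no exceptional
fiber. Otherwise there are two, passing on opposite sides of that fiber. Call
$N_j$ \textit{switched} if $P$ and $Q$ use different ones. In that case let $U_j$
be the piece of $N_j$, cut along $P$, that contains the exceptional fiber. If
nothing is switched, then $Q$ is $P$ or a tubing of~$P$.

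Suppose that only $N_1$ is switched, say with $U_1\subset V$, and let $a$ be its
curve. The manifold $W_E\cup U_1$ is cut from one side of $Q$ by incompressible
annuli, so it is a handlebody, and $a$ is primitive in $W_E$. By
Lemma~\ref{lem:cable}, $a$ is a $V$-curve, and $Q$ is $\partial V_a\cap E$ or one
of its tubings. Tubing along $\kappa_W$ gives $\tau_a$. In the other two cases
$W\cup U_1$ is a solid torus. This is immediate if $Q$ is a position, and for the
tubing along $\kappa_V$ it holds because the meridian of $K$ is primitive in
$W_E\cup U_1$. So $a$ is longitudinal, and $Q$ gives $T_a$ or one of its tunnels.

Suppose finally that both are switched. By Lemma~\ref{lem:cable}, their curves
$a$ and $a'$ are nonseparating. With suitable orientations, $a-a'$ is homologous
in $P$ to the meridian $\mu$. If $U_1$ and $U_2$ both lay in $V$, then $a$ and
$a'$ would be divisible by the same $p\geq2$ in $H_1(V_E)$, whereas $\mu$ is not.
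The same holds for $W$. So we may assume that $V_E=R_V\cup U_1$ and $W_E=R_W\cup
U_2$.

The sides of $Q$ show that $R_V\cup U_2$ and $R_W\cup U_1$ are handlebodies too.
Hence $a$ and $a'$ are primitive in $R_V$. Since $R_V=V_a\cap E$, so is $\mu$,
and any two of $a$, $a'$, $\mu$ form a basis of $H_1(R_V)$. Adding $2$-handles
along any two therefore gives a ball. By Gordon's second theorem, $R_V$ is a
product between the two pairs of pants, and likewise so is $R_W$. Thus
$\overline{E-N}$ is the product of a pair of pants and a circle. This has no
hyperbolic Dehn filling, which is a contradiction. The proof of
Theorem~\ref{thm:all} is complete.

\section{The regular tunnels}
\label{sec:regular}

In this section $K$ is any $(1,1)$-knot, and $a$ is a $V$-curve with $q\geq2$. We
use the notations $C$, $x$, $y$ and $u$ of Section~\ref{sec:flat}.

Put $H=V_a\cup N(\kappa_W)$, and let $\delta$ be the meridian disk of $\kappa_W$.
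Then $K_\delta$ is the nontrivial torus knot $a$. For each cone point $v$ of $C$,
some spanning arc of the annulus $T-N(a)$ misses $\sigma_v$. The part of the
collar $V_a$ over this arc is a disk $\tau_v$ in $H$, disjoint from $\delta$. Its
knot is
\[K_v=\sigma_v\cup\kappa_W\ .\]
In particular $\tau_x=\tau_a$. Different cone points give different disks, since
$\sigma_v$ is the only arc missing both $a$ and $\partial\tau_v$. If $v$ and $v'$
are adjacent in $C$, then $\{\delta,\tau_v,\tau_{v'}\}$ is a triangle, dual to
the spine $\kappa_W\cup\sigma_v\cup\sigma_{v'}$ of $H$. Hence
\begin{equation}\label{eq:arc}
\text{the tunnel $\tau_a$ is represented by the arc $\sigma_u$.}
\end{equation}

\begin{proposition}\label{prop:regular}
If $K_u$ is trivial, then $\tau_a$ is not regular. If $y$ lies on the edge $xu$,
then $K_u$ is trivial or $K$ is a (possibly trivial) torus knot. If $y$ does not
lie on $xu$ and $K_u$ is nontrivial, then $\tau_a$ is regular, with principal
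pair $\{\delta,\tau_u\}$. In case {\rm(M)}, $K_u$ is nontrivial whenever $y$ lies
on no edge of $C$ at~$u$.
\end{proposition}

\begin{proof}
The first statement holds because $\tau_x$ is disjoint from $\tau_u$. Let
$v_1v_2$ be the edge of $C$ that contains $y$, with $v_1$ the end nearer to~$x$.

In case (M), the cone point $b$ of $B$ is adjacent to $v_1$ and $v_2$. If
$v_1=x$, then $K$ is a torus knot. Suppose that $v_1\neq x$. The spine dual to
$\{\delta,\tau_{v_1},\tau_{v_2}\}$ is isotopic to the $\theta$-curve
$\sigma_b\cup\sigma_{v_1}\cup\sigma_{v_2}$ in $T$. The slopes $b-v_1$ and $v_2-b$
of its other two cycles are the Farey parents of the slope of $a$. By
\cite[Section 5]{CMtorus}, $\delta$ is the middle tunnel of $a$ and
$\{\tau_{v_1},\tau_{v_2}\}$ is its principal pair. The triangles given by the
edges of $C$ from $v_1$ to $x$ continue the chain leading to $\delta$ without
backtracking. So the new disks are all nonprimitive, and $\tau_x$ has principal
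pair $\{\delta,\tau_u\}$. This proves the statements in case~(M).

In case (S), the cone point $v$ is $v_1$ or $v_2$. A vertical edge joins it to
$B$, so $K_v$ is trivial. If $y$ lies on $xu$, then $v$ is $x$ or $u$, and we are
done. Otherwise suppose that $K_u$ is nontrivial. Then $u$ separates $x$ from $v$
in $C$, so the edge $\{\delta,\tau_u\}$ separates $\tau_x$ from the primitive
disk $\tau_v$. Neither end of this edge is primitive. It therefore separates
$\tau_x$ from the whole primitive subcomplex, and it is the principal pair.
\end{proof}

A chain of triangles whose last triangle contains $\delta$ passes through the
chain leading to $\delta$, and retains $\delta$ from then on. So
Theorem~\ref{thm:regular} follows. In case (M), $\delta$ is a middle tunnel, as
in the splitting constructions of~\cite{CMsplit,CMiter}. In case (S) it is an
upper or lower tunnel.

\section{Counting the curves}
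\label{sec:count}

Assume again that $K$ is hyperbolic and not $2$-bridge. Call a $V$- or $W$-curve
$a$ \textit{active} if it is longitudinal or $\tau_a$ is regular. By
Theorem~\ref{thm:all}, these are the curves to be counted. We state the results
for $V$-curves, and we reflect the coordinate axes whenever it is convenient.

\begin{proposition}\label{prop:triangle}
Suppose that there is an active $V$-curve, and that it is not the only $V$-curve.
\begin{enumerate}
\item[(i)] All $V$-curves have the same cone point $x$, and none is longitudinal.
Their paths from $x$ to $B$ are straight segments in a Euclidean triangle
$\Delta$ with apex $x$ and base in~$B$.
\item[(ii)] At most two of them are active. If two are, then there is no
longitudinal $W$-curve, and any active $W$-curve gives the same tunnel as one of
these two.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $C$ and $x$ belong to the active curve, and $C'$ and $x'$ to another
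$V$-curve.
\smallskip

\noindent\textsl{Step 1.} If $x'\neq x$, then some tree of slope $(1,g)$ through
$x$ meets~$B$.
\smallskip

Since $d_V\geq2$, the paths from $x$ and $x'$ to $B$ begin by crossing the same
two vertical strips. Both curves have $p\geq2$, so both paths go from the first
strip to the second through the interior of a vertical edge. The closures of two
strips share at most one edge, so it is the same edge for both. Take coordinates
$[0,1]\times\R$ on the first strip, with $x=(0,0)$, with $x'=(0,k)$ for some
$k\geq1$, and with this edge equal to $\{1\}\times[g,g+1]$.

Let $\Lambda$ be the strip of slope $(1,g)$ that contains the interior of the
edge. The path from $x$ enters $\Lambda$ from below, so it ends in or above
$\Lambda$. The path from $x'$ enters from above, so it ends in or below
$\Lambda$. Since $B$ contains both ends, it meets $\Lambda$, and hence crosses
it. So $B$ meets the tree along the bottom of $\Lambda$, which contains~$x$.
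\smallskip

\noindent\textsl{Step 2.} The triangle.
\smallskip

Whether or not $x'=x$, two trees through $x$ meet $B$. Any two such trees,
together with $B$, bound a flat disk with three corners. Its other boundary
angles are positive multiples of $\pi$. By the Gauss--Bonnet theorem they all
equal $\pi$, and the disk is a Euclidean triangle.

Enlarge it to a maximal triangle $\Delta$ with apex $x$ and base in $B$. The base
has length at most $1$, since by Lemma~\ref{lem:far} its interior contains no
cone point. Every tree through $x$ that meets $B$ forms a triangle with a tree
running through the interior of $\Delta$. By maximality, its path to $B$ lies
in~$\Delta$.

Place $\Delta$ in the plane with $x$ at the origin and the base at height $h>0$.
By maximality, the two sides contain primitive lattice points $e_1=(p_1,q_1)$ and
$e_2=(p_2,q_2)$ with $q_1,q_2<h$. There is no lattice point in the interior of
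$\Delta$, so $\det(e_1,e_2)=\pm1$. The point $e_1+e_2$ lies beyond the base, so
$q_1+q_2>h$. Since $A$ misses $B$, no segment from $x$ in $\Delta$ is vertical.
We may therefore assume that
\[2\leq q_1<q_2<h<q_1+q_2\ ,\qquad 1\leq p_1\leq p_2\ .\]
Every slope in $\Delta$ has $q\geq2$ and $p\geq p_1$.
\smallskip

\noindent\textsl{Step 3.} The active curves through $x$.
\smallskip

A slope interior to $\Delta$ has $q>h$. So $y$ lies on the edge $xu$, and by
Proposition~\ref{prop:regular} such a curve is not active. Only $e_1$ and $e_2$
remain.

Suppose that the curve of slope $e_2$ is active. Here $u=e_2$, and $h=q_2+r$ with
$0<r<q_1$. Condition (S) would require $r=1$ and $v=u$, which makes $K_u$
trivial. So (M) holds. Then $\det(e_2,b)=\pm1$, so $r\equiv\pm q_1\pmod{q_2}$.
Hence $r=q_2-q_1$, and
\[b=e_2+f\ ,\qquad\text{where } f=e_2-e_1=(p_2-p_1,r)\ .\]
The knot $K_u$ is the torus knot of slope $f$. It is nontrivial, so both
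coordinates of $f$ are at least $2$. Since $\det(e_1,f)=\pm1$ and $r<q_1$, we
have $p_1\geq p_2-p_1\geq2$.

If the curve of slope $e_1$ is active, then $p_1\geq2$ by definition. In either
case no slope $(1,g)$ occurs in $\Delta$, so $x'=x$ by Step~1. This proves (i)
and the first statement of~(ii).
\smallskip

\noindent\textsl{Step 4.} The $W$-curves, when $e_1$ and $e_2$ are both active.
\smallskip

The tree of slope $f$ through $b$ contains $e_2$ and $e_1$. The triangle
$xe_1e_2$ lies in the closure of a strip $\Lambda$ of slope $f$, with $x$ on the
opposite side from $e_1e_2$. The tree $A$ crosses $\Lambda$ and meets our tree
beyond $e_1$. So this tree gives a $W$-curve $c$, of type (M), and $c$ is not
longitudinal. By~\eqref{eq:arc}, $\tau_c$ is represented by $\sigma_{e_2}$, and
so is the tunnel of the $V$-curve of slope~$e_2$.

Suppose that some $W$-curve other than $c$ is active. By (i), applied to $W$, the
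path of $c$ from $b$ to $A$ lies in a Euclidean triangle with apex $b$. It passes
through the cone points $e_2$ and $e_1$, so it is a side of that triangle. Hence
it makes angle $\pi$ on the same side at both points. At $e_1$ this is the side
of $\Lambda$. So $b$ also lies on the boundary of $\Lambda$, and it is adjacent
to $x$, contrary to Lemma~\ref{lem:far}.
\end{proof}

\begin{lemma}\label{lem:long}
If there is a longitudinal $V$-curve, then $d_V>d_W$.
\end{lemma}

\begin{proof}
Let $x=u_0,\ldots,u_n=y$ be its path from $A$ to $B$. Each edge crosses one
horizontal strip and $p$ vertical strips, and all these strips are distinct. The
tree $A$ crosses the first horizontal strip, so $d_W\leq n-1$. In particular
$n\geq3$.

Those of the $np$ vertical strips that $B$ crosses come last along the path, and
the others separate $A$ from $B$. Suppose that $B$ crosses more than $p+1$ of
them. Then it crosses the last two that are crossed by $u_{n-2}u_{n-1}$, so it
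contains an end of the vertical edge that they share. This point lies on the
boundary of the horizontal strip containing $u_{n-2}u_{n-1}$. It is separated
from $y$ by the next horizontal strip, which is impossible since $B$ is
horizontal. So $d_V\geq(n-1)p-1\geq2n-3>n-1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:positions}]
Proposition~\ref{prop:triangle} allows at most one longitudinal curve of each
kind, and Lemma~\ref{lem:long} shows that the two kinds cannot both occur. By
Theorem~\ref{thm:all}, it remains to compare $T$ and $T_a$ for a longitudinal
$V$-curve~$a$.

These tori share the annulus $S=T-N(a)$. The longitudinal curve of $T_a$ is the
core of $T_a-S$, and it winds $p$ times around the solid torus containing
$\kappa_W$. By uniqueness, an equivalence from $T$ to $T_a$ may be assumed to
preserve $S$, and it exchanges $\kappa_V$ and $\kappa_W$. So it reverses the
orientation of $S$ and takes $\sigma_i$ to $\sigma_{n-i}$. Reversing the
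orientation and reversing the order each negate the twists, so $j_i=j_{n-i}$.

Conversely, suppose that the twist sequence is a palindrome. Take an
orientation-reversing homeomorphism $\psi$ of $S$ that carries
$(\sigma_0,\sigma_1)$ to $(\sigma_n,\sigma_{n-1})$. By induction it takes each
$\sigma_i$ to $\sigma_{n-i}$. So $\psi\times(-1)$ preserves $K$, up to isotopy,
in the bicollar $S\times[-1,1]$. It acts by $\pm1$ on the homology of the
boundary torus, so it extends over the complementary solid torus. There it
exchanges the two classes of annuli bounded by $\partial S$. So it takes $T$
to~$T_a$.
\end{proof}

\begin{proof}[Proof of the bounds in Theorem~\ref{thm:count}]
A torus knot has one position~\cite{Morimoto} and at most one regular
tunnel~\cite{BRZ,Moriah}. A satellite or $2$-bridge knot has at most two
positions up to equivalence, and no regular tunnel~\cite{MS,Kobayashi,KS}.

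For any other $(1,1)$-knot, each active curve contributes one position or one
regular tunnel. If there are two active curves of the same kind, then
Proposition~\ref{prop:triangle} gives $n=1$ and $r\leq2$. Otherwise there are at
most two active curves in all, and at most one is longitudinal. So $n\leq2$ and
$n+r\leq3$.
\end{proof}

\section{Applications}
\label{sec:applications}

We first complete Theorem~\ref{thm:count} by giving examples. The pairs $(1,0)$,
$(1,1)$ and $(2,0)$ occur among torus knots and $2$-bridge knots. For the other
two, note that any vertical tree $A$ and horizontal tree $B$ in $\F$ define a
$(1,1)$-position.

Let $a$ and $c$ be the vectors $(2,3)$ and $(3,4)$, or else $(2,1)$ and $(3,2)$.
We use the same letters for the curves that they will define. The triangle with
vertices
\[x=0\ ,\qquad u_2=2a\ ,\qquad v=2a-c\]
has no interior lattice point, so it lifts to $\F$. Let $u_1$ be the midpoint of
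$xu_2$. Choose an edge $u_2b$ of slope $c$ that makes an angle greater than
$2\pi$ with $u_2u_1$. Let $A$ pass through $x$ and $B$ through~$b$.

Since $\det(a,c)=\pm1$, the edge $u_2b$ crosses one strip of slope $a$. So the
tree through $x$, $u_1$ and $u_2$ gives a $V$-curve $a$ of type (M), and it meets
$B$ beyond $u_2$. The edge $xv$ crosses one vertical strip. So the tree through
$b$, $u_2$ and $v$ gives a $W$-curve $c$ of type (S), and it meets $A$ beyond
$v$. By Proposition~\ref{prop:regular}, $\tau_c$ is regular if the knot
$K'=\sigma_{u_2}\cup\kappa_V$ is nontrivial. The knots of its principal pair are
then $c$ and~$K'$.
\smallskip

\noindent\textsl{Case I.} $a=(2,3)$ and $c=(3,4)$.
\smallskip

Here $K'$ has winding number $2$ in the solid torus $V_a$, whose core is a
trefoil. So $K'$ has genus at least $2$, and $\tau_c$ is regular. By
Proposition~\ref{prop:regular}, $\tau_a$ is also regular. One of the knots of its
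principal pair is a trefoil, and this is not so for $\tau_c$. The two tunnels are
inequivalent, and $(n,r)=(1,2)$.
\smallskip

\noindent\textsl{Case II.} $a=(2,1)$ and $c=(3,2)$.
\smallskip

Pushing $\sigma_{u_2}$ into $W$ gives a position of $K'$ whose horizontal tree
passes through $u_2=(4,2)$. That tree crosses the strip of slope $a$ containing
our triangle, and reaches the cone point $(5,2)$, which is adjacent to $x$. So
$K'$ is the $(5,2)$ torus knot, and $\tau_c$ is regular. Hence $K$ is neither a
satellite nor $2$-bridge. It is not a torus knot either, since the principal pair
of a middle tunnel gives torus knots whose slopes are Farey neighbors.

The curve $a$ is longitudinal. Its path runs for two edges along a strip on its
right, turns at $u_2$, and then runs for two edges along a strip on its left. So
its twist sequence has the form $(\pm1,j,\mp1)$, which is not a palindrome. By
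Theorem~\ref{thm:positions}, $(n,r)=(2,1)$.

An upper or lower tunnel of a knot that is not $2$-bridge is disjoint from just
one primitive disk~\cite{CMtree}, so it determines its position. No homeomorphism
of $(S^3,K)$ exchanges the sides of $T$, or those of $T_a$, by
Lemma~\ref{lem:long}. So this knot has five inequivalent tunnels.

\begin{proof}[Proof of Corollary~\ref{cor:chiral}]
Torus knots are chiral. So are the satellite $(1,1)$-knots, since their
companions are torus knots~\cite{MS}. Let $K$ be hyperbolic and not $2$-bridge,
and suppose that a homeomorphism $\varphi$ of $(S^3,K)$ reverses the orientation
of~$S^3$.

Suppose that there is a longitudinal curve $a$. The longitudinal curves of $T$
and $T_a$ have the same surface framing $\pm p$, while that of $\varphi(T)$ has
the opposite framing. This contradicts Theorem~\ref{thm:positions}. So there is
no longitudinal curve, and we may assume that $\varphi(T)=T$. After composing with
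the hyperelliptic involution, we may also assume that $\varphi$ fixes $z$ and
$w$. It then induces an isometry of $\F$ preserving $A\cup B$. The shortest path
from $A$ to $B$ is unique, since these convex sets have different slopes.

If $\varphi$ exchanges $V$ and $W$, the derivative of the isometry is a
quarter-turn. It cannot then exchange the two directions of the path at its
midpoint, as it must. If $\varphi$ preserves $V$, the derivative is a reflection
in a coordinate axis, and the path is fixed pointwise. The path then leaves $A$
horizontally and reaches $B$ vertically, so it turns at a cone point. But a
reflection fixes only one direction at a cone point.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Berge} J. Berge, \emph{A classification of pairs of disjoint nonparallel
primitives in the boundary of a genus two handlebody}, preprint (2009).

\bibitem{BS} J. Berge and M. Scharlemann, \emph{Multiple genus $2$ Heegaard
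splittings: a missed case}, Algebr. Geom. Topol. 11 (2011).

\bibitem{BRZ} M. Boileau, M. Rost and H. Zieschang, \emph{On Heegaard
decompositions of torus knot exteriors and related Seifert fibre spaces}, Math.
Ann. 279 (1988).

\bibitem{CMtree} S. Cho and D. McCullough, \emph{The tree of knot tunnels}, Geom.
Topol. 13 (2009), 769--815.

\bibitem{CMtorus} S. Cho and D. McCullough, \emph{Cabling sequences of tunnels of
torus knots}, Algebr. Geom. Topol. 9 (2009), 1--20.

\bibitem{CMsemi} S. Cho and D. McCullough, \emph{Semisimple tunnels},
arXiv:1006.5232.

\bibitem{CMsplit} S. Cho and D. McCullough, \emph{Middle tunnels by splitting},
arXiv:1108.3425.

\bibitem{CMiter} S. Cho and D. McCullough, \emph{Iterated splitting and the
classification of knot tunnels}, arXiv:1108.3671.

\bibitem{CMZ} M. Cohen, W. Metzler and A. Zimmermann, \emph{What does a basis of
$F(a,b)$ look like?}, Math. Ann. 257 (1981).

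\bibitem{Dean} J. Dean, \emph{Small Seifert-fibered Dehn surgery on hyperbolic
knots}, Algebr. Geom. Topol. 3 (2003).

\bibitem{GH} H. Goda and C. Hayashi, \emph{Genus two Heegaard splittings of
exteriors of $1$-genus $1$-bridge knots}, I and II, arXiv:1009.2134 and
arXiv:1009.2279.

\bibitem{Gordon} C. McA. Gordon, \emph{On primitive sets of loops in the boundary
of a handlebody}, Topology Appl. 27 (1987).

\bibitem{Hayashi} C. Hayashi, \emph{$1$-genus $1$-bridge splittings for knots},
Osaka J. Math. 41 (2004), 371--426.

\bibitem{Johnson} J. Johnson, \emph{Bounding the stable genera of Heegaard
splittings from below}, J. Topol. 3 (2010).

\bibitem{KLS} A. Kent, C. Leininger and S. Schleimer, \emph{Trees and mapping
class groups}, J. Reine Angew. Math. 637 (2009).

\bibitem{Kobayashi} T. Kobayashi, \emph{Classification of unknotting tunnels for
two bridge knots}, Geom. Topol. Monogr. 2 (1999).

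\bibitem{KS} T. Kobayashi and O. Saeki, \emph{The Rubinstein--Scharlemann graphic
of a $3$-manifold as the discriminant set of a stable map}, Pacific J. Math. 195
(2000).

\bibitem{Moriah} Y. Moriah, \emph{Heegaard splittings of Seifert fibered spaces},
Invent. Math. 91 (1988).

\bibitem{Morimoto} K. Morimoto, \emph{On minimum genus Heegaard splittings of
some orientable closed $3$-manifolds}, Tokyo J. Math. 12 (1989).

\bibitem{MS} K. Morimoto and M. Sakuma, \emph{On unknotting tunnels for knots},
Math. Ann. 289 (1991).

\bibitem{OZ} R. Osborne and H. Zieschang, \emph{Primitives in the free group on
two generators}, Invent. Math. 63 (1981).

\bibitem{RS1} H. Rubinstein and M. Scharlemann, \emph{Comparing Heegaard
splittings of non-Haken $3$-manifolds}, Topology 35 (1996).

\bibitem{RS2} H. Rubinstein and M. Scharlemann, \emph{Genus two Heegaard
splittings of orientable three-manifolds}, Geom. Topol. Monogr. 2 (1999),
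489--553.

\bibitem{Saito} T. Saito, \emph{Genus one $1$-bridge knots as viewed from the
curve complex}, Osaka J. Math. 41 (2004), 427--454.

\end{thebibliography}

\end{document}
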